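\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{example}[defn]{Example}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{claim}[defn]{Claim}

\newcommand{\KH}{\operatorname{KH}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\sExt}{\widehat{\operatorname{Ext}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\RHom}{R\mathcal{H}om}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
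\newcommand{\cK}{\mathcal{K}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\Cu}{\mathsf{cup}}
\newcommand{\Ca}{\mathsf{cap}}
\newcommand{\ep}{\varepsilon}

\numberwithin{equation}{section}
\title{The Khovanov homology of torus knots and cable links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give an explicit algebraic model for the rational Khovanov homology, in all bidegrees, of every torus knot and every $(p,pn)$-torus link.
The model is a weight space of a free differential graded algebra.
Equivalently, it is the Koszul complex of one vector field on a tower of $\mathbf{P}^1$-bundles, twisted by a line bundle.
This is the description suggested by conjectures of Gorsky, Negu\c{t} and Rasmussen.
We then show that the Khovanov homology groups of all sufficiently twisted $p$-strand cables of a knot are spaces of sections of finitely many coherent sheaves, twisted by powers of an ample line bundle.
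As applications, we find the exact asymptotic growth of the Khovanov homology of torus links on $p$ strands, and we obtain the Gorsky--Oblomkov--Rasmussen description of its stable limit.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}
All knots and links in this paper are oriented and lie in the $3$-sphere.
Khovanov \cite{Kh} attached to a link $L$ a bigraded homology group which categorifies the Jones polynomial.
We use rational coefficients and write $\KH^{i,j}(L)$ for the part of homological degree $i$ and $q$-grading $j$.

Let $T_{p,m}$ be the positive $(p,m)$-torus link, and let $K(p,m)$ be the $(p,m)$-cabling of a knot $K$.
The triply graded homology of $T_{p,m}$ is known \cite{HM}, and so is its Khovanov homology for $p\leq 3$ \cite{Kh,St,Tu}.
For general $p$ the results are partial.
Sto\v{s}i\'c \cite{St} computed the top homological degree of $\KH(T_{2k,2kn})$, and Tagami \cite{Ta} treated the top degree for $T_{2k+1,(2k+1)n}$ and for the cables $K(2k,2kn)$ with $n$ large.
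Ren \cite{Re} bounded the support of $\KH(T_{p,p})$ and $\KH(T_{p,p+1})$.
Simplifications of the Khovanov complex of torus braids are studied in \cite{CGLS,Ke}.

Here we describe the whole homology. The main results are Theorems~\ref{main1} and \ref{main2}.

Fix $p\geq 2$ and $\ep\in\{0,1\}$.
Let $A_p^\ep$ be the free graded-commutative $\Q$-algebra on the entries of four upper triangular $p\times p$ matrices $X,N,c,R$ and two row vectors $\gamma,\eta$ of length $p$.
The generators are listed below, where $h=j-i$. All other matrix entries are zero.
When $\ep=1$, the diagonal entries of $X$ are all equal to a single generator $x$.
\[
\begin{array}{c|c|c|c}
\text{generator}&\text{range}&\text{parity}&\text{bidegree}\\ \hline
X_{ij}&h\geq 0&\text{even}&(2h,\,2h+2)\\
N_{ij}&h\geq 1&\text{even}&(2h-2,\,2h-2)\\
c_{ij}&h\geq 1&\text{odd}&(2h-1,\,2h)\\
R_{ij}&h\geq 1+\ep&\text{odd}&(2h-1,\,2h)\\
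\gamma_j&1\leq j\leq p&\text{even}&(2j-2,\,2j-2)\\
\eta_j&1\leq j\leq p&\text{odd}&(2j-1,\,2j+2)
\end{array}
\]
The differential is the derivation $\partial$ of bidegree $(-1,0)$ given by the matrix equations
\begin{gather*}
\partial c=-c^2,\qquad \partial X=Xc-cX,\qquad \partial N=Nc-cN,\qquad \partial\gamma=\gamma c,\\
\partial R=XN-NX-cR-Rc,\qquad \partial\eta=\gamma X^2-\eta c.
\end{gather*}
Let $\mathbf{e}_1,\dots,\mathbf{e}_p$ be the standard basis of $\Z^p$.
Give the $(i,j)$ entry of each matrix the weight $\mathbf{e}_j-\mathbf{e}_i$, and give $\gamma_j$ and $\eta_j$ the weight $\mathbf{e}_j$.
The part $A_p^\ep(d)$ of weight $d\in\Z^p$ is a subcomplex, and it is finite-dimensional in each $q$-grading.

\begin{thm}\label{main1}
Let $2\leq p\leq m$. Suppose that $\gcd(p,m)=1$ and $\ep=1$, or that $p$ divides $m$ and $\ep=0$.
Put $d_i=\lceil im/p\rceil-\lceil (i-1)m/p\rceil$. Then for all $i$ and $j$ we have
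\[
\KH^{i,\,j+(p-1)m-p}(T_{p,m})\cong H^{i,j}\bigl(A_p^\ep(d),\partial\bigr).
\]
\end{thm}

Since $T_{p,m}=T_{m,p}$, this covers every nontrivial positive torus knot.
We deduce it from a geometric formula (Theorem~\ref{geom}) which holds for a larger family of braids.

The equations $XN=NX$ and $\gamma X^2=0$ define a flag Hilbert scheme of points on a double line.
Gorsky, Negu\c{t} and Rasmussen \cite[Section~1]{GNR} conjectured that triply graded homology is computed on the flag Hilbert scheme of the plane, and that the Koszul differential of the section $x^2$ leads from it to Khovanov homology.
Theorem~\ref{main1} establishes a formula of this form directly, without passing through triply graded homology.
Oblomkov and Rozansky \cite{OR2} proved the analogous formula for their triply graded theory.
They also defined $\mathfrak{gl}_N$ theories by such differentials \cite{OR3}, but to our knowledge the $\mathfrak{gl}_2$ version has not been identified with Khovanov homology.

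Our second result concerns cables of an arbitrary knot.

\begin{thm}\label{main2}
Let $K$ be a knot, let $p\geq 2$ and $m$ be integers, and put $k=\lfloor p/2\rfloor$.
There is a torus-equivariant coherent sheaf $\cH$ on a projective variety, with support of dimension at most $k$, such that
\[
\KH(K(p,m+pn))\otimes\C\cong H^0(\cH(n))
\]
for all sufficiently large $n$.
Moreover, for large $n$ the total dimension is a polynomial in $n$ of degree at most $k$, and
\[
\sum_{i,j}t^iq^j\dim_\Q\KH^{i,j}(K(p,m+pn))=\sum_{b=0}^{k}\varphi_b(t,q)\bigl(t^{2b(p-b)}q^{p(p-1)+2b(p-b+1)}\bigr)^n
\]
with rational functions $\varphi_b$ which do not depend on $n$.
\end{thm}

With each full twist, the term $b=k$ moves by $(2k^2,6k^2)$ if $p=2k$ and by $(2k(k+1),6k(k+1))$ if $p=2k+1$.
These are the rates found in \cite{St,Ta} for the top degree.
For torus links we can compute the leading coefficient of the polynomial.

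\begin{cor}\label{growth}
Fix $k\geq 1$. As $m\to\infty$, we have
\begin{align*}
\dim_\Q\KH(T_{2k,m})&=\Bigl(\frac{m}{k}\Bigr)^k+O(m^{k-1}),\\
\dim_\Q\KH(T_{2k+1,m})&=(k+2)\Bigl(\frac{2m}{2k+1}\Bigr)^k+O(m^{k-1}).
\end{align*}
\end{cor}

One affine chart of our model gives the rational form of a conjecture of Gorsky, Oblomkov and Rasmussen \cite{GOR}.
Ballinger, Gorsky, Hogancamp and Wang \cite{BGHW} had constructed a spectral sequence from the complex below to the stable homology.

\begin{cor}\label{stable}
Fix $p$, $i$ and $j$. For large $m$, the group $\KH^{i,j+(p-1)m-p}(T_{p,m})$ is the homology in bidegree $(i,j)$ of
\[
\Q[u_0,\dots,u_{p-1}]\otimes\textstyle\bigwedge[\xi_0,\dots,\xi_{p-1}],\qquad \partial\xi_l=\sum_{a+b=l}u_au_b,
\]
where $u_l$ and $\xi_l$ have bidegrees $(2l,2l+2)$ and $(2l+1,2l+4)$.
\end{cor}

Theorem~\ref{main1} does not give a closed formula for each Betti number, and it does not cover the links with $1<\gcd(p,m)<p$.
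Theorem~\ref{main2} and both corollaries do cover those links.
We do not consider torsion.

The proofs start from the description of Khovanov homology by coherent sheaves due to Cautis and Kamnitzer \cite{CK}.
There, as in \cite{BR}, line bundles act as affine braids rather than ordinary braids.
We introduce a function $W$ on their variety and pass to the singularity category of the hypersurface $W=0$.
This does not change the homology of a link, but it makes the first line bundle trivial, and so full twists become line bundles.
Trivializing the first line bundle is also how Oblomkov and Rozansky \cite{OR1} treat full twists in their theory.

Section~\ref{prelim} reviews the construction of Cautis and Kamnitzer and two tools from commutative algebra.
Theorems~\ref{main1} and \ref{main2} are proved in Sections~\ref{torus} and \ref{cable}, and the corollaries in Section~\ref{apply}.
Some technical proofs are postponed to Section~\ref{appendix}.

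\section{Khovanov homology}\label{prelim}
From now on we work over $\C$. This does not affect any dimensions.
We write $D(Y)$ for the bounded derived category of coherent sheaves on $Y$.
When objects are equivariant, $\Ext$ means the full Ext group, regarded as a representation.

\subsection{A geometric definition of Khovanov homology}
Put $O=\C[[z]]$, and let $e_1,e_2$ be the standard basis of $\C((z))^2$.
A \emph{lattice} is a free $O$-submodule of rank two. Put $\Lambda_0=Oe_1\oplus Oe_2$.
Let $Y_r$ be the variety of chains of lattices
\[
\Lambda_0\subset\Lambda_1\subset\dots\subset\Lambda_r,\qquad \dim\Lambda_i/\Lambda_{i-1}=1,\quad z\Lambda_i\subset\Lambda_{i-1}.
\]
It is a tower of $r$ $\mathbf{P}^1$-bundles, with line bundles $\cL_i=\Lambda_i/\Lambda_{i-1}$.
For $0<i<r$, let $E_i=\{\Lambda_{i+1}=z^{-1}\Lambda_{i-1}\}$ be the zero divisor of $z\colon\cL_{i+1}\to\cL_i$.
Let $E_0$ be the divisor $\{z^{-1}e_2\in\Lambda_1\}$.
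The complement of $E_0\cup\dots\cup E_{r-1}$ is the affine space $\mathbf{A}^r$ of chains
\begin{equation}\label{cell}
\Lambda_i=\Lambda_0+Oz^{-i}(e_1+u(z)e_2),\qquad u(z)=u_0+u_1z+\dots+u_{r-1}z^{r-1}.
\end{equation}

The group $SL_2\times\C^\times$ acts on $Y_r$, where $\C^\times$ rescales $z$ with weight $2$.
Let $\bT$ be its diagonal torus, and let $\alpha,\kappa$ be the characters for which the function $u_l$ has weight $\alpha\kappa^l$.
To an element of cohomological degree $i$ and weight $\alpha^k\kappa^l$ we assign the \emph{bidegree}
\begin{equation}\label{bideg}
(2l-i,\ 2k+2l).
\end{equation}
For $1\leq i\leq r$ and $d\in\Z^r$, put
\[
\cM_i=\cO(E_0+\dots+E_{i-1}),\qquad \cM^d=\cM_1^{d_1}\otimes\dots\otimes\cM_r^{d_r}.
\]
These are $\bT$-equivariant as sheaves of rational functions. Up to a character, $\cM_i\cong\cL_i^{-1}$.

For $0<i<r$, the divisor $E_i$ is a $\mathbf{P}^1$-bundle over $Y_{r-2}$.
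The functor $\Cu_i\colon D(Y_{r-2})\to D(Y_r)$ pulls back to $E_i$, tensors with $\cL_i$ and pushes forward.
Let $\Gamma_i\subset Y_r\times Y_r$ be the reduced scheme of pairs of chains which agree except possibly at $\Lambda_i$.
Let $\sT_i$ be the Fourier--Mukai functor with kernel $\cO_{\Gamma_i}$.
In the next theorem, a shift is a cohomological shift together with a character of $\C^\times$.

\begin{thm}[\cite{CK}]\label{CK}\leavevmode
\begin{enumerate}
\item Up to shifts, the left and right adjoints of $\Cu_i$ are the same functor $\Ca_i$.
The composition $\Ca_i\Cu_i$ is a sum of two shifts of the identity, in different cohomological degrees.
\item The kernel $\cO_{\Gamma_i}$ is invertible. Up to a character, its inverse is $\cO_{\Gamma_i}\otimes(\cL_{i+1}^{-1}\boxtimes\cL_i)$.
The ideal of the diagonal in $\Gamma_i$ is a line bundle on $E_i\times_{Y_{r-2}}E_i$, and up to a shift it is the Fourier--Mukai kernel of $\Cu_i\Ca_i$.
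\item Suitable shifts of $\Cu_i$, $\Ca_i$ and $\sT_i^{\pm1}$ define an invariant of oriented tangles, and the shift at a crossing depends only on its type.
For a link $L$, the part of this invariant of cohomological degree $i$ and $\C^\times$-grading $j$ is $\KH^{i+j,j}(L)\otimes\C$.
\end{enumerate}
\end{thm}

We now specialize to braid closures.
A point of $Y_{2r}$ determines a second chain $\Lambda'_0\subset\dots\subset\Lambda'_r=\Lambda_r$, where $\Lambda'_{r-i}=z^i\Lambda_{r+i}$.
For $\ep\in\{0,1\}$, define a closed subscheme
\[
Z_\ep=\{\Lambda'_0=\Lambda_0,\ \Lambda_i\subset\Lambda'_{i+\ep}\text{ for }0<i<r\}\subset Y_{2r}.
\]
Then $Z_0\cong Y_r$. Both $Z_0$ and $Z_1$ lie in the locus $\{\Lambda_0'=\Lambda_0\}$, which is a Springer fibre of dimension $r$ \cite[Section~2]{CK}.
We let the braid generator $\sigma_i$ $(0<i<r)$ act on $D(Y_{2r})$ by $\sT_i^{-1}$.

\begin{claim}\label{trivial}
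For every braid $\beta$ on $r$ strands, $SL_2$ acts trivially on $\Ext(\cO_{Z_0},\beta\cO_{Z_0})$.
\end{claim}

\begin{claim}\label{coxeter}
We have $\sT_{r-1}\cdots\sT_1\cO_{Z_0}\cong\cO_{Z_1}$.
\end{claim}

Both claims are proved in Section~\ref{appendix}.

\begin{prop}\label{normal}
Let $\beta$ be a braid on $r$ strands, with exponent sum $w$ and closure $\overline\beta$. Then
\[
\KH^{i,j+w-r}(\overline\beta)\otimes\C\cong\Ext(\cO_{Z_0},\beta\cO_{Z_0})^{i,j},
\]
where the right side is bigraded by \eqref{bideg}.
\end{prop}
\begin{proof}
The $r$ nested cups give the object $\cO_{Z_0}\otimes\det(\Lambda_r/\Lambda_0)$, and this determinant commutes with $\sT_1,\dots,\sT_{r-1}$.
By adjunction, the Ext group is the invariant in Theorem~\ref{CK}(3) of $\overline\beta$ or of its mirror image, up to a shift. We only have to fix the conventions.

For $r=1$ we have $Z_0=E_1$, with local equation $1/u_1$. Its normal bundle is therefore $\Omega^1\otimes\kappa$, and $\Ext^2(\cO_{Z_0},\cO_{Z_0})$ has weight $\kappa$.
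The homology of the unknot lies in one homological degree, so the weight $\kappa^l$ corresponds to the $\C^\times$-grading $-2l$.
By Claim~\ref{trivial}, the bidegree in Theorem~\ref{CK}(3) is then the negative of \eqref{bideg}.
Negating both gradings corresponds to taking the mirror image.
Hence the right side is the Khovanov homology of $\overline\beta$ for all $\beta$, or of its mirror image for all $\beta$, up to a shift $a_r+wb$ with $a_r,b\in\Z^2$.

For the trivial braid, and for $\sigma_1$ on two strands (by Claim~\ref{coxeter}), the lowest nonzero Ext group is a one-dimensional $\Hom$ of bidegree $(0,0)$.
It corresponds to the class with the least value of $j-i$ in the homology of an unlink.
This gives $a_r=(0,-r)$ and $b=(0,1)$.

Finally, restriction to the diagonal gives a map $\sT_1\to\mathrm{id}$ which is invertible away from $E_1$.
So for $r=2$ there is a nonzero invariant morphism $\sT_1^3\cO_{Z_0}\to\cO_{Z_0}$.
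The trefoil corresponding to $\sigma_1^3$ thus has $\KH^{0,1}\neq0$, and it is the positive one.
\end{proof}

\subsection{Main tools}
Let $U$ be a smooth connected quasi-projective $\bT$-variety, and let $W$ be a nonzero function of weight $\alpha\kappa^{-1}$.
Let $\iota\colon\Sigma\to U$ be its zero scheme.
Let $\tau$ be a variable of cohomological degree $2$ and weight $\alpha^{-1}\kappa$. Its bidegree is $(0,0)$.

\subsubsection{Stable Ext groups}
For $A,A'\in D(\Sigma)$, the standard triangle $A(-\Sigma)[1]\to L\iota^*\iota_*A\to A$ gives a triangle
\begin{equation}\label{triangle}
\tau\cdot\RHom_\Sigma(A,A')\to\RHom_\Sigma(A,A')\to\RHom_U(\iota_*A,\iota_*A').
\end{equation}
The last term is bounded, so $\Ext^{i}_\Sigma(A,A')\cong\Ext^{i+2}_\Sigma(A,A')$ as bigraded spaces for large $i$. Put
\[
\sExt(A,A')=\Ext^i_\Sigma(A,A')\oplus\Ext^{i+1}_\Sigma(A,A')\qquad(i\gg0).
\]
These are the morphism spaces of the singularity category \cite{Bu,Or}.
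Call $A'$ \emph{negligible} if $\sExt(A,A')=0$ for all $A$.
An object supported in the smooth locus of $\Sigma$ is negligible, and autoequivalences of $D(\Sigma)$ preserve negligible objects.
A morphism with negligible cone induces isomorphisms on $\sExt(A,-)$.

\subsubsection{A resolution over a hypersurface}
We write $\iota_\omega$ for contraction with $\omega$.

\begin{thm}[{\cite{Tate}, \cite[Section~7]{Ei}}]\label{tate}
Let $s$ be an invariant regular section of an equivariant vector bundle $\cV$ on $U$, with zero scheme $Z$.
Let $\omega\colon\cV\to\cO_U$ be homogeneous with $\omega(s)=W$.
Then, for any coherent sheaf $\mathcal{F}$ on $\Sigma$,
\[
\RHom_\Sigma(\cO_Z,\mathcal{F})\cong\bigl(\textstyle\bigwedge^\bullet\cV\otimes\mathcal{F}\otimes\C[\tau],\ s\wedge{}+\tau\iota_\omega\bigr),
\]
where $\bigwedge^a\cV$ has cohomological degree $a$.
\end{thm}

The references prove the exactness of the underlying resolution of $\cO_Z$, which is a local statement.

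\section{The Khovanov homology of a torus knot}\label{torus}
This section contains the proof of Theorem~\ref{main1}. We begin with its geometric form.

Define $\nu\in\mathfrak{sl}_2$ by $\nu e_1=0$ and $\nu e_2=e_1$, and let $v$ be the vector field on $Y_r$ generated by $\nu$.
On the cell \eqref{cell}, its flow is $u\mapsto u/(1+tu)$. Hence
\begin{equation}\label{field}
v=-\sum_{l=0}^{r-1}f_l\frac{\partial}{\partial u_l},\qquad f_l=\sum_{a+b=l}u_au_b.
\end{equation}
Put $\Omega_0^a=\Omega^a_{Y_r}$ and $\Omega^a_1=\Omega^a_{Y_r}(\log(E_1+\dots+E_{r-1}))$.
The field $v$ is tangent to $E_1,\dots,E_{r-1}$, so we have Koszul complexes $(\Omega_\ep^\bullet,\iota_v)$, as in the work of Carrell and Lieberman \cite{CL}.
We compute their hypercohomology $\mathbb{H}$ with a $\bT$-invariant affine cover.
To a \v{C}ech $b$-cochain of $a$-forms of weight $\alpha^k\kappa^l$ we assign the bidegree
\begin{equation}\label{formdeg}
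(a-b+2l,\ 2a+2k+2l).
\end{equation}
Both differentials have bidegree $(-1,0)$.

Define commuting braids by $J_1=1$ and $J_{i+1}=\sigma_iJ_i\sigma_i$.
The product $J_1\cdots J_p$ is the full twist on the first $p$ strands.

\begin{thm}\label{geom}
Let $\ep\in\{0,1\}$ and $d\in\Z^r$.
Let $\beta=(\sigma_1\cdots\sigma_{r-1})^\ep J_1^{d_1}\cdots J_r^{d_r}$, with exponent sum $w$. Then
\[
\KH^{i,j+w-r}(\overline\beta)\otimes\C\cong\mathbb{H}^{i,j}\bigl(Y_r,(\Omega^\bullet_\ep\otimes\cM^d,\iota_v)\bigr).
\]
\end{thm}

Theorem~\ref{geom} will follow from Lemmas~\ref{twist} and \ref{bundle}. We first construct the function $W$.

\begin{defn}
Put $\Lambda_-=z^{-1}\C[z^{-1}]^2$.
Let $U\subset Y_{2r}$ be the open set where $\C((z))^2=\Lambda'_0\oplus\Lambda_-$.
At a point of $U$, the lattice $\Lambda'_0$ contains exactly one element of $e_1+\Lambda_-$.
Let $-W$ be the coefficient of $z^{-1}e_2$ in this element, and put $\Sigma=\{W=0\}$.
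\end{defn}

The function $W$ has weight $\alpha\kappa^{-1}$, and $\Sigma$ contains the subscheme $\{\Lambda'_0=\Lambda_0\}$.
Both $U$ and $W$ are defined in terms of $\Lambda_{2r}$ alone.

\begin{lem}\label{smooth}
The differential $dW$ does not vanish at any point of $E_0\cap U$.
\end{lem}
\begin{proof}
Let $g_t$ be the $\C((z))$-linear map with $g_te_1=e_1+tz^{-1}e_2$ and $g_te_2=e_2$.
It preserves $\Lambda_-$ and the lattice $Oe_1\oplus Oz^{-1}e_2$, which is the value of $\Lambda_1$ on $E_0$.
Applying $g_t$ to $\Lambda_1,\dots,\Lambda_{2r}$ therefore defines a flow on $E_0\cap U$.
This flow changes $W$ to $W-t$.
\end{proof}

\begin{lem}\label{twist}
The functors $\sigma_1,\dots,\sigma_{r-1}$ lift to autoequivalences of $D(\Sigma)$, compatibly with $\iota_*$.
Let $\tilde\beta$ be a word in the $\sigma_i^{\pm1}$ and the functors $\cM_i^{\pm1}\otimes-$ $(i\leq r)$.
Let $\beta$ be the braid obtained by replacing each $\cM_i$ with $J_i$, and let $w$ be its exponent sum. Then
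\[
\KH^{i,j+w-r}(\overline\beta)\otimes\C\cong\sExt(\cO_{Z_0},\tilde\beta\cO_{Z_0})^{i,j}.
\]
\end{lem}
\begin{proof}
\emph{Step 1: the lifts.}
The correspondence $\Gamma_i$ does not change $\Lambda_{2r}$.
So the two kernels in Theorem~\ref{CK}(2) restrict to sheaves on the fibre product $U\times_{\mathbf{A}^1}U$ formed with $W$.
Their supports are proper over each factor.
Their convolution relative to $\mathbf{A}^1$, in either order, is a complex whose direct image in $U\times U$ is the structure sheaf $\cO_\Delta$ of the diagonal.
Direct image under a closed embedding is exact and fully faithful on sheaves, so the relative convolution is itself $\cO_\Delta$.
This identification is $\bT$-equivariant, because $\cO_\Delta$ has only one $SL_2$-linearization on $Y_{2r}\times Y_{2r}$.

The map $W\colon U\to\mathbf{A}^1$ is flat. Hence derived restriction to the fibre $\Sigma\times\Sigma$ commutes with convolution and sends $\cO_\Delta$ to $\cO_\Delta$.
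By the projection formula, the functors defined by the restricted kernels commute with $\iota_*$.
In particular they preserve $D(\Sigma)$, and they are inverse to each other.

\emph{Step 2: removing the line bundles.}
The formula for the inverse kernel says that $\sigma_i\cong\cM_i^{-1}\sT_i\cM_{i+1}$ up to a character.
Away from $E_i$, the correspondence $\Gamma_i$ is the diagonal and $\cM_{i+1}=\cM_i$.
Restricting to a $\bT$-fixed point outside $E_i$ shows that the character is trivial. Thus
\[
\cM_{i+1}\cong\sigma_i\cM_i\sigma_i,
\]
and we may assume that the only line bundles in $\tilde\beta$ are $\cM_1^{\pm1}$.
For any $A\in D(\Sigma)$, the canonical section of $\cM_1=\cO(E_0)$ gives an invariant morphism $A\to\cM_1\otimes A$.
Its cone is supported on $E_0$, and so is negligible by Lemma~\ref{smooth}.
Deleting the letters $\cM_1^{\pm1}$ one at a time, we obtain
\[
\sExt(\cO_{Z_0},\tilde\beta\cO_{Z_0})\cong\sExt(\cO_{Z_0},\beta\cO_{Z_0}).
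\]

\emph{Step 3: comparison with $U$.}
For the pair $(\cO_{Z_0},\beta\cO_{Z_0})$, the triangle \eqref{triangle} gives an exact sequence
\[
\cdots\to\tau\Ext^{i-2}_\Sigma\to\Ext^i_\Sigma\to\Ext^i_U\xrightarrow{\ \delta\ }\tau\Ext^{i-1}_\Sigma\to\cdots.
\]
Since $Z_0\subset U$, the groups $\Ext_U$ are those of Proposition~\ref{normal}.
By Claim~\ref{trivial}, the exponent of $\alpha$ is zero in all their weights.
We have $\Ext^i_\Sigma=0$ for $i\ll0$, so induction on $i$ shows that the exponent of $\alpha$ is at most $0$ on $\Ext^i_\Sigma$.
It is then at most $-1$ on the target of $\delta$, and hence $\delta=0$.
It follows that $\Ext^i_\Sigma\cong\bigoplus_{n\geq0}\tau^n\Ext_U^{i-2n}$.
As $\tau$ has bidegree $(0,0)$, we get $\sExt\cong\Ext_U$ as bigraded spaces. Now apply Proposition~\ref{normal}.
\end{proof}

\begin{lem}\label{bundle}
Let $\ep\in\{0,1\}$.
On an invariant neighborhood of $Z_0$ in $U$, there are $\cV$, $s$ and $\omega$ as in Theorem~\ref{tate} such that the zero scheme of $s$ is $Z_\ep$.
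Moreover $\cV|_{Z_0}\cong\Omega^1_\ep\otimes\kappa$, and $\omega|_{Z_0}$ is contraction with $v$.
\end{lem}
\begin{proof}
\emph{Step 1: linear algebra on $U$.}
Put $F=\Lambda_r\cap\Lambda_-$. This is a vector bundle of rank $r$ on $U$, and $\Lambda_r=F\oplus\Lambda_0=F\oplus\Lambda'_0$.
The two decompositions give two complete flags $F_i\cong\Lambda_i/\Lambda_0$ and $F'_i\cong\Lambda'_i/\Lambda'_0$ in $F$.
They also give two operators $N$ and $N'$ on $F$ induced by $z$, with $NF_i\subset F_{i-1}$ and $N'F'_i\subset F'_{i-1}$.

Let $C\colon F\to\C^2$ take the coefficient of $z^{-1}$, and let $B\colon\C^2\to F$ be the projection of the constant vectors along $\Lambda'_0$.
For $f\in F$ we have $zf=Nf+Cf$. Therefore
\begin{equation}\label{relations}
N'=N+BC,\qquad \tr(CB)=\tr N'-\tr N=0,\qquad W=\tr(\nu CB).
\end{equation}
Also $f=\sum_{l\geq0}z^{-l-1}CN^lf$. So the pair $(N,C)$ is \emph{stable}: the kernel of $C$ contains no nonzero $N$-invariant subspace.

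Let $\End_l\subset\End F$ be the subbundle of maps sending $F_i$ into $F'_{i+l}$ for every $i$, where $F'_{r+1}=F$.
The equation $B=0$ says that $\Lambda'_0$ contains $e_1$ and $e_2$, that is, that $\Lambda'_0=\Lambda_0$.
Hence, as a scheme, $Z_\ep$ is defined by the conditions $B=0$ and $\mathrm{id}\in\End_\ep$.

\emph{Step 2: the bundle.}
Consider the map
\[
\Phi\colon\End F\oplus\Hom(\C^2,F)\to\End F,\qquad\Phi(a,b)=N'a-aN-bC.
\]
It sends $\End_\ep\oplus\,0$ into $\End_{\ep-1}$.
It is surjective along $Z_0$, where $N'=N$.
Indeed, if $g$ is orthogonal to the image under the trace form, then $gN=Ng$ and $Cg=0$, so $g=0$ by stability.
Define
\[
\cV\subset(\End F/\End_\ep)\oplus\Hom(\C^2,F)
\]
by the condition $\Phi(a,b)\in\End_{\ep-1}$ and, when $\ep=1$, the additional condition $\tr(Cb)=0$.

Along $Z_0$ we have $\tr(Cb)=-\tr\Phi(a,b)$, and the trace does not vanish on $\End_0$.
So these linear conditions are independent along $Z_0$, and hence on an invariant neighborhood of it.
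There $\cV$ is a subbundle. Its rank is $2r-r=r$ if $\ep=0$, and $2r-(r-1)-1=r$ if $\ep=1$.
It is equivariant once the second summand is twisted by the character which makes $B$ invariant.

By \eqref{relations}, $s=(\mathrm{id},B)$ is a section of $\cV$, and $\omega(a,b)=\tr(\nu Cb)$ satisfies $\omega(s)=W$.
The zero scheme of $s$ is $Z_\ep$. It has dimension at most $r$, while $U$ is smooth of dimension $2r$. Hence $s$ is regular.

\emph{Step 3: restriction to $Z_0$.}
Let $\mathbf{B}\subset GL_r$ be the upper triangular group, with Lie algebra $\mathfrak{b}$ and nilradical $\mathfrak{n}$.
Choosing bases of $F$ adapted to the flag $F_\bullet$ presents $Y_r$ as the free quotient by $\mathbf{B}$ of the stable pairs $(N,C)\in\mathfrak{n}\oplus\Hom(\C^r,\C^2)$.
Here $E_i=\{N_{i,i+1}=0\}$ for $i>0$, and $v$ is induced by the vector field $(0,\nu C)$. Put
\[
(\mathfrak{a},\mathfrak{m})=(\mathfrak{b},\mathfrak{n})\ \text{ if }\ep=0,\qquad
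(\mathfrak{a},\mathfrak{m})=(\mathfrak{n}\oplus\C\cdot\mathrm{id},[\mathfrak{n},\mathfrak{n}])\ \text{ if }\ep=1.
\]
There is an exact sequence of associated bundles on $Y_r$,
\begin{equation}\label{tangent}
0\to\mathfrak{a}\to\mathfrak{m}\oplus\Hom(\C^r,\C^2)\to(\Omega^1_\ep)^\vee\to0,
\end{equation}
whose first map is $X\mapsto([X,N],-CX)$.
For $\ep=0$ this is the tangent sequence of the quotient.
For $\ep=1$, the logarithmic vector fields upstairs are freely generated by $\mathfrak{m}\oplus\Hom(\C^r,\C^2)$ and the $r-1$ fields $N_{i,i+1}\,\partial/\partial N_{i,i+1}$.
The action maps $\mathfrak{b}/\mathfrak{a}$ isomorphically onto the quotient spanned by these $r-1$ fields, and \eqref{tangent} follows.

Pair $(a,b)$ with $(\dot N,\dot C)\in\mathfrak{m}\oplus\Hom(\C^r,\C^2)$ by $\tr(a\dot N)+\tr(\dot Cb)$.
Along $Z_0$ this is a perfect pairing, since $\End_\ep=\mathfrak{m}^\perp$.
The pairing of $(a,b)$ with $([X,N],-CX)$ is $\tr(X\Phi(a,b))$.
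Thus $\cV|_{Z_0}$ is the annihilator of $\mathfrak{a}$, which is $\Omega^1_\ep$ up to a character, and $\omega$ is the pairing with $(0,\nu C)$.
Since $\omega$ multiplies weights by $\alpha\kappa^{-1}$ and $\iota_v$ multiplies them by $\alpha$, the character is $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{geom}]
By Lemma~\ref{twist} and Claim~\ref{coxeter}, the shifted Khovanov homology of $\overline\beta$ is
\[
\sExt\bigl(\cO_{Z_0},(\sigma_1\cdots\sigma_{r-1})^\ep(\cM^d|_{Z_0})\bigr)\cong\sExt(\cO_{Z_\ep},\cM^d|_{Z_0}).
\]
Claim~\ref{coxeter} is valid in $D(\Sigma)$ because an object whose direct image under $\iota$ is a sheaf is determined by that sheaf.
The right side may be computed on any neighborhood of $Z_0$.
The section $s$ vanishes on $Z_0$, so Theorem~\ref{tate} and Lemma~\ref{bundle} give
\begin{equation}\label{local}
\RHom_\Sigma(\cO_{Z_\ep},\cM^d|_{Z_0})\cong\Bigl(\bigoplus_{a,n\geq0}\tau^n\,\Omega^a_\ep\otimes\kappa^a\otimes\cM^d,\ \tau\iota_v\Bigr),
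\end{equation}
where the displayed summand has degree $a+2n$.
Allowing $n<0$ does not change the hypercohomology in large degrees.
Two consecutive large degrees therefore add up to the whole hypercohomology of $(\Omega^\bullet_\ep\otimes\cM^d,\iota_v)$.
Because of the factor $\kappa^a$, the bidegree \eqref{bideg} becomes \eqref{formdeg}.
\end{proof}

Two more statements are needed for Theorem~\ref{main1}. They are proved in Section~\ref{appendix}.
The first is known (see \cite{GL,OR2}), and we include a proof to fix conventions.

\begin{lem}\label{braid}
If $\gcd(p,m)=1$ and $d$ is as in Theorem~\ref{main1}, then the closure of $\sigma_1\cdots\sigma_{p-1}J_1^{d_1}\cdots J_p^{d_p}$ is $T_{p,m}$, and the exponent sum is $(p-1)m$.
\end{lem}

\begin{lem}\label{algebra}
If $d_i\geq1$ for all $i$, then
\[
\mathbb{H}^{i,j}\bigl(Y_p,(\Omega_\ep^\bullet\otimes\cM^d,\iota_v)\bigr)\cong H^{i,j}(A^\ep_p(d))\otimes\C.
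\]
\end{lem}

\begin{proof}[Proof of Theorem~\ref{main1}]
If $m=pn$, then $T_{p,m}$ is the closure of $(J_1\cdots J_p)^n$. If $\gcd(p,m)=1$, we use Lemma~\ref{braid}.
In both cases $m\geq p$ gives $d_i\geq1$, so Theorem~\ref{geom} and Lemma~\ref{algebra} apply.
\end{proof}

\begin{example}
For the trefoil we have $p=2$, $\ep=1$ and $d=(2,1)$. Here
\[
\partial\gamma_2=\gamma_1c_{12},\qquad\partial\eta_1=x^2\gamma_1,\qquad\partial\eta_2=2x\gamma_1X_{12}+x^2\gamma_2-\eta_1c_{12}.
\]
The homology of $A^1_2(d)$ has a basis consisting of $\gamma_1^3N_{12}$, $x\gamma_1^3N_{12}$, $\gamma_1^3X_{12}$ and a cycle containing the monomial $x\gamma_1^2\eta_2$.
Their bidegrees are $(0,0)$, $(0,2)$, $(2,4)$ and $(3,8)$.
We recover the Poincar\'e polynomial $q+q^3+t^2q^5+t^3q^9$.
\end{example}

\section{The Khovanov homology of a cable link}\label{cable}
We prove Theorem~\ref{main2} for a more general family of links.
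Let $\beta$ be any braid on $r\geq p$ strands.
Let $L_n$ be the closure of $(J_1\cdots J_p)^n\beta$, and let $w_n=w_0+np(p-1)$ be the exponent sum of this braid.
The cables $K(p,m+pn)$ form such a family: take the $p$-parallel of a braid representing $K$ and multiply it by a suitable power of $\sigma_1\cdots\sigma_{p-1}$.

Let $\Gr_p$ be the variety of lattices $\Lambda\supset\Lambda_0$ with $\dim\Lambda/\Lambda_0=p$.
It is closed in the Grassmannian of $p$-planes in $z^{-p}\Lambda_0/\Lambda_0$.
We linearize the Pl\"ucker line bundle $\cO(1)$ so that its pullback to $Y_p$ is $\cM_1\otimes\dots\otimes\cM_p$.
For $0\leq b\leq p$, let $\theta_b$ be the Pl\"ucker coordinate which is nonzero at the $\bT$-fixed point $Oz^{b-p}e_1\oplus Oz^{-b}e_2$.
The surjection $Y_p\to\Gr_p$ is an isomorphism over $\{\theta_0\neq0\}$, and it identifies this set with the cell $\mathbf{A}^p$ of \eqref{cell}.
On the cell, $\theta_0=1$, and the other Pl\"ucker coordinates are, up to sign, the minors of the matrix of multiplication by $u(z)$ modulo $z^p$.
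In particular $\theta_b$ has the bidegree of $u_{p-b}^b$, which is
\begin{equation}\label{theta}
(2b(p-b),\ 2b(p-b+1)).
\end{equation}

\begin{lem}\label{fixed}
Put $k=\lfloor p/2\rfloor$.
The set $S=\{\Lambda\in\Gr_p\mid\nu\Lambda\subset\Lambda\}$ is irreducible, of dimension $k$ and degree $k!$.
The sections $\theta_0,\dots,\theta_k$ have no common zero on $S$.
\end{lem}
\begin{proof}
Suppose that $\Lambda\cap\C((z))e_1=Oz^{b-p}e_1$. Then the image of $\Lambda$ modulo $\C((z))e_1$ is $Oz^{-b}e_2$, so $\nu\Lambda=Oz^{-b}e_1$.
Hence $\Lambda\in S$ if and only if $b\leq k$, that is, if and only if $\Lambda\supset Oz^{k-p}e_1\oplus Oe_2$.
This identifies $S$ with $\Gr_k$, compatibly with $\cO(1)$.

The map $Y_k\to\Gr_k$ is birational. Put $x_i=c_1(\cL_i^{-1})$ on $Y_k$.
The line bundle $\cL_i$ is a subbundle of $z^{-1}\Lambda_{i-1}/\Lambda_{i-1}$, which has rank two and trivial class in $K$-theory.
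So $x_i^2=0$, and $(x_1+\dots+x_k)^k=k!\,x_1\cdots x_k$ has degree $k!$.

The common zero set of $\theta_0,\dots,\theta_k$ in $S$ is projective and $\bT$-invariant, and it has no fixed point. By Borel's fixed point theorem it is empty.
\end{proof}

\begin{prop}\label{sheaf}
There is a graded $\bT$-equivariant coherent sheaf $\cH$ on $\Gr_p$, supported in $S$, such that
\[
\KH^{i,j+w_n-r}(L_n)\otimes\C\cong H^0(\Gr_p,\cH(n))^{i,j}
\]
for all sufficiently large $n$ and all $i,j$.
If $r=p$, then $\cH|_{\mathbf{A}^p}$ is the homology of the Koszul complex of $f_0,\dots,f_{p-1}$, bigraded as in Corollary~\ref{stable}.
\end{prop}
\begin{proof}
Let $\pi\colon\Sigma\to\Gr_p$ send a chain to $\Lambda_p$, and put
\[
\cH^i=R^i\pi_*\RHom_\Sigma(\cO_{Z_0},\beta\cO_{Z_0}).
\]
The complex on the right is bounded below, and its cohomology sheaves are coherent and supported on the projective variety $Z_0$.
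Hence $\cH^i$ is coherent, and it is zero for $i\ll0$.
By \eqref{triangle}, there is an $i_0$ such that $\cH^{i+2}\cong\tau\cH^i$ for $i\geq i_0$. Put $\cH=\cH^{i_0}\oplus\cH^{i_0+1}$.

Up to characters there are only finitely many sheaves $\cH^i$.
By Serre's theorem, for large $n$ none of the $\cH^i(n)$ has higher cohomology.
The Leray spectral sequence then gives
\[
\Ext^i_\Sigma(\cO_{Z_0},\pi^*\cO(n)\otimes\beta\cO_{Z_0})\cong H^0(\Gr_p,\cH^i(n))
\]
for every $i$. The stated isomorphism follows from Lemma~\ref{twist}.

Apply Lemma~\ref{bundle} with $\ep=0$. Along $Z_0$ the map $ds$ is surjective and $dW=\omega\circ ds$.
So $\Sigma$ is smooth at every point of $Z_0$ where $v\neq0$, and in particular at every point of $Z_0$ over $\Gr_p\setminus S$.
Over this open set the complex $\RHom_\Sigma(\cO_{Z_0},\beta\cO_{Z_0})$ is bounded, so $\cH$ vanishes there.

Finally let $r=p$.
The correspondences $\Gamma_1,\dots,\Gamma_{p-1}$ preserve $\Lambda_p$, and over $\mathbf{A}^p$ they are equal to the diagonal.
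So $\cH|_{\mathbf{A}^p}$ does not depend on $\beta$. For the trivial braid it is given by \eqref{local} and \eqref{field}, with $\xi_l=-du_l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
The first assertion is Proposition~\ref{sheaf} together with Lemma~\ref{fixed}.
For large $n$, the total dimension is the Hilbert polynomial of $\cH$, which has degree at most $k$.

By Lemma~\ref{fixed}, the Koszul complex of $\theta_0,\dots,\theta_k$ with coefficients in $\cH(n)$ is exact.
For large $n$ it remains exact after taking global sections.
By \eqref{theta} and the formula for $w_n$, the Poincar\'e polynomials of the links $L_n$ therefore satisfy the linear recurrence with characteristic polynomial
\[
\prod_{b=0}^k\bigl(\lambda-t^{2b(p-b)}q^{p(p-1)+2b(p-b+1)}\bigr).
\]
Its roots are distinct elements of $\Q(t,q)$, and the last assertion follows.
\end{proof}

\section{Applications to torus links with many twists}\label{apply}
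We apply Proposition~\ref{sheaf} with $r=p$ to the $p$ braids $\beta=(\sigma_1\cdots\sigma_{p-1})^{m_0}$, $0\leq m_0<p$.
Then $L_n=T_{p,m}$ with $m=m_0+pn$.

\begin{proof}[Proof of Corollary~\ref{growth}]
Let $\ell$ be the length of $\cH$ at the generic point of $S$.
By Lemma~\ref{fixed}, the Hilbert polynomial of $\cH$ is $\ell n^k+O(n^{k-1})$.
So we must show that $\ell=2^k$ if $p=2k$, and that $\ell=2^k(k+2)$ if $p=2k+1$.

We have $S\cap\mathbf{A}^p=\{u_0=\dots=u_{p-k-1}=0\}$.
Let $P$ be the local ring of $\mathbf{A}^p$ at its generic point.
It is regular with parameters $u_0,\dots,u_{p-k-1}$, and $u_{p-k}$ is a unit.
Modulo the square of the maximal ideal,
\[
f_{p-k+i}\equiv2(u_{p-k}u_i+u_{p-k+1}u_{i-1}+\dots+u_{p-k+i}u_0)\qquad(0\leq i<k).
\]
Hence these $k$ elements are part of a regular system of parameters.
Let $\overline P$ be the quotient by them. Then $\ell$ is the total length of the Koszul homology of $f_0,\dots,f_{p-k-1}$ over $\overline P$.

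If $p=2k$, then $\overline P$ is a field in which these $k$ elements vanish. Thus $\ell=2^k$.

If $p=2k+1$, then $\overline P$ is a discrete valuation ring.
After an invertible linear change, $k$ of the $k+1$ remaining elements are zero.
Thus $\ell=2^k\ell_0$, where $\ell_0$ is the length of $P/(f_0,\dots,f_{p-1})$.

To compute $\ell_0$, write $u=Gh$ with $G$ monic of degree $k+1$ and $\deg h<k$.
The map $(G,h)\mapsto Gh$ is \'etale along the locus $\{G=z^{k+1},\ h(0)\neq0\}$, and it maps this locus isomorphically onto an open subset of $S$.
Near this locus, the equations $u^2\equiv0\pmod{z^p}$ are equivalent to $G^2\equiv0\pmod{z^{2k+1}}$.
Write $G=z^{k+1}g(1/z)$ with $g(y)=1+g_1y+\dots+g_{k+1}y^{k+1}$.
The equations become $g(y)^2=1+2g_1y$, that is,
\[
g(y)=\sum_{i\geq0}\binom{1/2}{i}(2g_1y)^i.
\]
None of these binomial coefficients is zero. So the equations express $g_2,\dots,g_{k+1}$ in terms of $g_1$ and impose $g_1^{k+2}=0$. Hence $\ell_0=k+2$.
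\end{proof}

\begin{proof}[Proof of Corollary~\ref{stable}]
The module $\bigoplus_{n\geq0}H^0(\cH(n))$ is finitely generated over the algebra generated by the Pl\"ucker coordinates.
The coordinate $\theta_0$ has bidegree $(0,0)$, and every other nonzero coordinate has positive $q$-grading.
So the part of the module in a fixed $q$-grading is finitely generated over $\C[\theta_0]$.
On this part, $\theta_0\colon H^0(\cH(n))\to H^0(\cH(n+1))$ is bijective for large $n$.
The direct limit is $H^0(\mathbf{A}^p,\cH)$, which is the stated Koszul homology by Proposition~\ref{sheaf}.
\end{proof}

\section{Appendix}\label{appendix}
It remains to prove Claims~\ref{trivial} and \ref{coxeter} and Lemmas~\ref{braid} and \ref{algebra}.

\begin{proof}[Proof of Claim~\ref{trivial}]
A line bundle on a connected projective $SL_2$-variety has at most one linearization.
Hence the adjunctions in Theorem~\ref{CK}(1) and the identifications in Theorem~\ref{CK}(2) hold $SL_2$-equivariantly.

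Call an object of $D(Y_{2l})$ a \emph{matching} if it is obtained from $\C\in D(Y_0)$ by $l$ cup functors.
A matching is a line bundle on a smooth connected projective subvariety.
Let $\mathcal{C}_{2l}$ be the triangulated subcategory of the $SL_2$-equivariant derived category generated by the matchings.
The cup functors preserve these categories.

If we forget equivariance, Theorem~\ref{CK}(1) and (3) show that a cap functor sends a matching to a shift of a matching, or to a sum of two such shifts in different degrees.
By uniqueness of linearizations, each nonzero cohomology sheaf of the result is equivariantly a matching.
So the cap functors also preserve the categories $\mathcal{C}_{2l}$.

By Theorem~\ref{CK}(2), there is a triangle relating $\sT_i$, the identity and a shift of $\Cu_i\Ca_i$.
Taking adjoints gives such a triangle for $\sT_i^{-1}$. Hence $\beta$ preserves $\mathcal{C}_{2r}$.
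Up to a shift, $R\Hom(\cO_{Z_0},\beta\cO_{Z_0})$ is obtained from $\C$ by applying $r$ cups, then $\beta$, and then $r$ caps.
It therefore lies in $\mathcal{C}_0$, which is generated by the trivial representation.
\end{proof}

\begin{proof}[Proof of Claim~\ref{coxeter}]
Let $Z^{(j)}$ be the subscheme defined by $\Lambda'_0=\Lambda_0$, by $\Lambda_i\subset\Lambda'_{i+1}$ for $0<i\leq j$, and by $\Lambda_i=\Lambda'_i$ for $j<i<r$.
Then $Z^{(0)}=Z_0$ and $Z^{(r-1)}=Z_1$. Each $Z^{(j)}$ lies in the Springer fibre, so it has dimension at most $r$.
We show by induction that $Z^{(j)}$ is Cohen--Macaulay of pure dimension $r$, and that $\sT_j\cO_{Z^{(j-1)}}\cong\cO_{Z^{(j)}}$.

Consider the $\mathbf{P}^1$-bundle over $Y_{2r}$ of lines in $\Lambda_{j+1}/\Lambda_{j-1}$.
Let $y$ be a local equation of $E_j$, and let $\zeta$ be a local equation of the section given by $\Lambda_j$.
On $\Lambda_{j+1}/\Lambda_{j-1}$, the operator $z$ has matrix $\left(\begin{smallmatrix}0&y\\0&0\end{smallmatrix}\right)$.
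A line defines a new chain exactly when it is killed by $z$ and contains the image of $z$.
These conditions define the reduced divisor $y\zeta=0$, which is therefore $\Gamma_j$.

Let $\pi_1,\pi_2$ be the two projections of $\Gamma_j$. Then $\pi_2$ maps the scheme $\pi_1^{-1}(Z^{(j-1)})$ isomorphically onto $Z^{(j)}$.
The inverse recovers the first chain by replacing $\Lambda_j$ with $\Lambda'_j$.
This is valid over any base ring, because $z$ acts on $\Lambda'_j/\Lambda_{j-1}$ by the scalar
\[
\tr(z\mid\Lambda'_j/\Lambda_0)-\tr(z\mid\Lambda_{j-1}/\Lambda_0)=0.
\]
Thus $Z^{(j)}$ is cut out by one equation in a $\mathbf{P}^1$-bundle over $Z^{(j-1)}$.
That bundle is Cohen--Macaulay of pure dimension $r+1$, so the equation is not a zero divisor.
It follows that $Z^{(j)}$ is Cohen--Macaulay of pure dimension $r$, and that $L\pi_1^*\cO_{Z^{(j-1)}}$ is the structure sheaf of $\pi_1^{-1}(Z^{(j-1)})$.
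Pushing forward by $\pi_2$ completes the induction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{braid}]
Regard braids as motions of the points $1,\dots,p\in\C$.
In $J_l$, the point $l$ goes once counterclockwise around the circle of radius $l$.
Let $\delta$ be the motion in which $2,\dots,p$ move one step to the left, while $1$ passes just below them to $p$.
According to the convention for composition, $\delta$ is $\sigma_1\cdots\sigma_{p-1}$ or the reversed word.
The $J_l$ are commuting palindromes, so the two choices give the same closure up to orientation, and torus knots are invertible.

The closure of $\delta J_1^{d_1}\cdots J_p^{d_p}$ is traced by one $p$-periodic curve $\rho(t)e^{2\pi\sqrt{-1}\,\vartheta(t)}$, with $\vartheta(t+p)=\vartheta(t)+m$.
At time $t$ the braid consists of the points with parameters in $t+\Z$.
Arrange that $\delta$ takes place during $I=(-1/4,1/4)$, and that the parameters in $I$ describe the point moving from $1$ to $p$.
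Then two points have the same radius only if one of them has its parameter in $I+p\Z$.
Since $d_p+\dots+d_{p-l+1}=\lfloor lm/p\rfloor$, we have
\begin{equation}\label{angle}
\lfloor lm/p\rfloor<\vartheta(t+l)-\vartheta(t)<\lfloor lm/p\rfloor+1\qquad(t\in I,\ 0<l<p).
\end{equation}
Keep $\rho$ fixed. Every continuous $\vartheta$ which satisfies \eqref{angle} and $\vartheta(t+p)=\vartheta(t)+m$ defines a closed braid.
These functions form a convex set, and the set contains $\vartheta(t)=mt/p$ because $\gcd(p,m)=1$.
For this choice the $p$ points always have distinct arguments, so $\rho$ can be deformed to a constant.
The result is the standard closed braid representing $T_{p,m}$, whose exponent sum is $(p-1)m$.
\end{proof}

The last proof is an elementary case of the principle that quantization commutes with reduction \cite{Te}.
Ma \cite{Ma} uses this principle in a related way for triply graded homology.

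\begin{proof}[Proof of Lemma~\ref{algebra}]
We use the notation of \eqref{tangent} with $r=p$.
Let $\mathfrak{Y}_p$ be the quotient stack by $\mathbf{B}$ of the space of all pairs $(N,C)$, stable or not. It contains $Y_p$ as an open subset.
Let $\cK_p$ be the Koszul complex over $\cO_{\mathfrak{Y}_p}\otimes\C[\mathfrak{a}]$ of the entries of
\[
([X,N],\ \nu C-CX)\in\mathfrak{m}\oplus\Hom(\C^p,\C^2),\qquad X\in\mathfrak{a}.
\]
By \eqref{tangent}, its restriction to $Y_p$ contains $(\Omega^\bullet_\ep,\iota_v)$ as a subcomplex.
Locally, $\dim\mathfrak{a}$ of the equations can be solved for $X$, and the remaining ones are the components of $v$.
So the inclusion is a quasi-isomorphism.
The bundle $\cM^d$ extends to $\mathfrak{Y}_p$ as a character of $\mathbf{B}$.

\emph{Step 1: cohomology on the stack.}
The cohomology of $\cK_p\otimes\cM^d$ on $\mathfrak{Y}_p$ is group cohomology of $\mathbf{B}$.
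It is computed by the part of weight $d$ in the Chevalley--Eilenberg complex of $\mathfrak{n}$, which adjoins the odd variables $c_{ij}$.
Let $\gamma$ and $\gamma'$ be the rows of $C$. The rows of $\nu C-CX$ are $\gamma'-\gamma X$ and $-\gamma'X$.
Use the first row of equations to eliminate $\gamma'$. Up to sign, the second row becomes $\gamma X^2$, and the resulting complex is $A^\ep_p(d)\otimes\C$.

To compare gradings, lift the action of $\bT$ so that $N$, $\gamma$, $\gamma'$ have weights $\kappa^{-1}$, $1$, $\alpha$.
The odd generators $R$ and $\eta$ play the roles of $dN$ and $d\gamma'$.
So \eqref{formdeg} extends to the grading in which $X,N,c,R,\gamma,\eta$ have bidegrees
\[
(0,2),\quad(-2,-2),\quad(-1,0),\quad(-1,0),\quad(0,0),\quad(1,4).
\]
On the part of weight $d$, this grading must be shifted so that the canonical section of $\cM^d$ has bidegree $(0,0)$.
That section is a monomial in $\gamma_1$ and the $N_{i,i+1}$.
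Adding $(2j-2,2j-2)$ for each unit of weight $\mathbf{e}_j$ achieves this, and it gives the table in Section~\ref{intro}.

It remains to show that restriction from $\mathfrak{Y}_p$ to $Y_p$ preserves the cohomology of $\cK_p\otimes\cM^d$.
We use induction on $p$, starting from $p=0$. When $\ep=1$, the variable $x$ is counted in the first column.
Let $\pi\colon\mathfrak{Y}_p\to\mathfrak{Y}_{p-1}$ forget the last column.

\emph{Step 2: restriction to $\pi^{-1}(Y_{p-1})$.}
The complex $R\pi_*(\cK_p\otimes\cM^d)$ is obtained by adjoining to $\cK_{p-1}$ the generators of the last column, including the $c_{ip}$, and taking the part whose last weight is $d_p$.
Apart from $X_{pp}$ when $\ep=0$, which is closed and has weight zero, these generators have weight $\mathbf{e}_p$ or $\mathbf{e}_p-\mathbf{e}_i$.

Order their three types as follows: odd Koszul generators; entries of $X$, $N$ and $C$; entries of $c$.
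The differential sends each type to a combination of later types, with coefficients in $\cK_{p-1}[X_{pp}]$.
Filter by type, and then filter the resulting representations of the Borel subgroup by characters.
We obtain a finite filtration whose quotients are direct sums of shifts of $\cK_{p-1}\otimes\cM^{d'}$ with $d'_i\geq d_i\geq1$.
By induction, restriction to $\pi^{-1}(Y_{p-1})$ preserves cohomology.

\emph{Step 3: restriction to $Y_p$.}
Over $Y_{p-1}$, the map $(N,C)\colon F_{p-1}\to F_{p-1}\oplus\C^2$ is injective. Let $V$ be its cokernel, a bundle of rank two.
Then $\pi^{-1}(Y_{p-1})=[V/\C^\times]$, and $Y_p=\mathbf{P}(V)$ is the complement of the zero section.

Work locally on $Y_{p-1}$.
The last column contains at most $p+1$ equations, and $X_{1p},\dots,X_{p-1,p}$ enter them through the injective map $-(N,C)$.
This is also true for $\ep=1$, because the omitted equation corresponds to the last row of $N|_{F_{p-1}}$, which is zero.
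So $p-1$ of the equations can be solved for these variables, and at most two equations remain.
Hence $\cK_p$ is quasi-isomorphic to a bounded complex of free $\cO_V$-modules whose generators have $\C^\times$-weight at most $2$.

The local cohomology of $\cO_V$ along the zero section has weights at most $-2$.
So the local cohomology of $\cK_p$ has weights at most $0$, and it vanishes in the weight $d_p\geq1$.
Removing the zero section therefore preserves cohomology.
\end{proof}

\end{document}
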